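# The energy barriers of the spherical $p$-spin model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the energy barrier separating a deep local minimum of the spherical pure $p$-spin Hamiltonian from all other local minima. For every $p\ge3$, for the ground state and for typical minima at each energy below the threshold, the barrier divided by $N$ converges to the explicit constant predicted by Ros, Biroli and Cammarota. We also compute the quenched complexity of the index-one saddles surrounding the minimum.

## 1 Introduction

How high must one climb to leave a deep minimum of a random function in high dimension? Is it necessary to reach the threshold energy, where saddles proliferate, or are there lower passes? Ros, Biroli and Cammarota [RBC19] studied these questions for the spherical pure $p$-spin model. Using replicas, they counted the critical points near a typical minimum and predicted the energy and position of the lowest pass. This article proves their prediction.

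Fix $p\ge3$. On $\mathbb S_N=\{\sigma\in\mathbb R^N:|\sigma|^2=N\}$ let
$$H_N(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},$$
with i.i.d. standard Gaussian coefficients. The *depth* of $\sigma$ is $-H_N(\sigma)/N$, and the *overlap* of two points is $\langle\sigma,\sigma'\rangle/N$. The *barrier* of a local minimum $\sigma$ is
$$\mathcal B(\sigma)=\inf_\pi\max_t H_N(\pi(t))-H_N(\sigma),$$
where $\pi$ ranges over continuous paths from $\sigma$ to another local minimum.

Set $E_\infty=2\sqrt{(p-1)/p}$ and $\gamma=2/E_\infty$. Let $\Omega(x)=\int\log|x-\lambda|\,\mu_{\rm sc}(d\lambda)$, with $\mu_{\rm sc}$ the semicircle law on $[-2,2]$. The complexity at depth $u\ge E_\infty$ is
$$\Sigma(u)=\tfrac12+\tfrac12\log(p-1)+\Omega(\gamma u)-\tfrac12u^2 .$$
It is decreasing and vanishes at some $E_0>E_\infty$. By [ABČ13, S17a], the depth of the ground state converges in probability to $E_0$. Also, for $u\in(E_\infty,E_0)$ and $\delta>0$, with probability tending to one at least $e^{N\Sigma(u)}$ critical points have depth in $[u-\delta,u+\delta]$.

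Let $u\in(E_\infty,E_0]$. We say that a property holds for *typical minima of depth $u$* if there is $c>0$ such that the following is true for all small $\delta>0$. With probability tending to one, all but at most $e^{N(\Sigma(u)-c)}$ critical points with depth in $[u-\delta,u+\delta]$ are local minima with that property. For $u=E_0$ no exception is allowed, so the ground state is included.

For $q\in(0,1)$ put
$$\Lambda(q)=\frac{(p-1)(1-q^2)}{1-q^{2p-2}},\qquad \theta(q)=q^{p-2}\Lambda(q).$$
The function $\theta$ is an increasing bijection of $(0,1)$. The annealed complexity of critical points of depth $v$ at overlap $q$ from a critical point of depth $u$ is
$$\Theta(q,v;u)=\frac{1+\log\Lambda}2+\Omega(\gamma v)-\frac{(v-q^pu)^2+pq^{2p-2}(1-q^2)\frac{(u-\theta v)^2}{1-\theta^2}}{2\,[1-q^{2p}-pq^{2p-2}(1-q^2)]}.\tag{1.1}$$
Up to normalization, this is the function of [CGP97, RBC19]. For $u>E_\infty$ and $v\ge E_\infty$, define $z,z_0\ge1$ by $z+1/z=\gamma v$ and $z_0+1/z_0=\gamma u$. Define $q_*(v,u)$ (for $v\neq u$) and $q_\circ(v,u)$ by
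$$\theta(q_*)=\min\Big(\frac z{z_0},\frac{z_0}z\Big),\qquad \theta(q_\circ)=\frac1{zz_0},$$
and set $\Theta_*(v,u)=\Theta(q_*,v;u)$. We will see that $\Theta_*(\cdot,u)$ has exactly one zero $E_*(u)$ in $(E_\infty,u)$.

Write $\mathcal C(\sigma,v)$ for the connected component of $\{H_N\le -Nv\}$ containing $\sigma$.

**Theorem 1.1.** *Let $p\ge3$, $u\in(E_\infty,E_0]$ and $E_*=E_*(u)$. For every small $\epsilon>0$ there are $c,\epsilon'>0$ such that typical minima $\sigma$ of depth $u$ satisfy the following.*

1. *$\mathcal C(\sigma,E_*+\epsilon)$ contains no critical point other than $\sigma$.*
2. *$\mathcal C(\sigma,E_*-\epsilon)$ contains at least $e^{cN}$ local minima.*
3. *Every critical point of $\mathcal C(\sigma,E_*-\epsilon')$ other than $\sigma$ has depth within $\epsilon$ of $E_*$, and overlap with $\sigma$ within $\epsilon$ of $q_*(E_*,u)$.*

*Hence $|\mathcal B(\sigma)/N-(u-E_*)|\le2\epsilon$. In particular, the ground state satisfies*
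$$\mathcal B(\sigma_{\rm gs})/N\to E_0-E_*(E_0)\quad\text{in probability.}$$

The Kac–Rice study of this landscape began with [ABČ13]. Second moments were treated in [S17a, SZ21], for saddles in [AG20], and for mixed models in [BSZ20, BS22]. The neighborhoods of deep minima were analyzed in [S17b], and barriers were used to bound spectral gaps in [GJ19, BJ18].

As far as we know, only bounds on $\mathcal B$ were available. If $E_1$ is the largest depth of an index-one saddle, then [ABČ13] and Morse theory place $\mathcal B(\sigma_{\rm gs})/N$ asymptotically between $E_0-E_1$ and $E_0-E_\infty$. The same lower bound is the constant in the recent one-sided Arrhenius estimate of [BK26]. For $p=3$ these bounds are about $0.004$ and $0.024$, while Theorem 1.1 gives about $0.019$, with $q_*\approx0.65$.

In physics, the value $E_*$ is due to [RBC19], and rare saddles were studied in [R20]. That the predicted saddles are connected to $\sigma$ was argued in [RBC21] by integrating dynamical mean-field equations.

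### 1.1 Idea and novelty of the proof

Our treatment of the index resembles the index transfer of Auffinger and Gold [AG20]. At a pair of critical points, each Hessian is a shifted GOE matrix bordered by one row and one column. They pass the index to the GOE minor by controlling the sign of the Schur complement.

Here the same decomposition appears where the Schur complement vanishes. The minor is the Hessian along a latitude around $\sigma$. The Schur complement is proportional to the second derivative of the energy along a curve of latitude minima. Both the index and the connectivity can then be read from a function of one variable. There are three steps.

1. A first moment shows that, in a cap around $\sigma$, no other critical point is deeper than $E_*$, and that the boundary of the cap is shallower than $E_*$.
2. We show that the relevant latitude minima exist in their annealed number. We replace the second moment by a high moment, and reduce it to equidistant tuples by Ramsey's theorem. An a priori bound at the barycenter leaves an elementary inequality, valid for all $p$.
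3. We follow these minima as the latitude varies. The first moment bound becomes a differential inequality for their energy. It forces the curves through a minimum and a saddle, and then deeper than $E_*$, where they must join $\sigma$.

Several ingredients have precedents. Truncating moments by bounds on bands is due to Huang and Sellke [HS23]. Barycenters of equidistant points are central to Subag's TAP approach [S24], and Ramsey's theorem is used to extract such tuples in [GK23]. Boosting a small probability by concentration goes back to Frieze [F90]. Critical points are continued in the radius in [BSZ20], and the convexity in Lemma 5.1 is Talagrand's condition for one-step symmetry breaking [T06].

### 1.2 Refinements of Theorem 1.1

The method also counts the higher passes.

**Theorem 1.2.** *Let $u\in(E_\infty,E_0]$, $v\in(E_\infty,E_*(u))$, $j\in\{0,1\}$ and $\epsilon>0$. For all small $\eta>0$, typical minima $\sigma$ of depth $u$ satisfy*
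$$\Big|\frac1N\log\mathcal N_j-\Theta_*(v,u)\Big|\le\epsilon,$$
*where $\mathcal N_j$ counts the critical points of index $j$ with depth within $\eta$ of $v$ and overlap at least $q_\circ(v,u)$ with $\sigma$. The same holds if the overlap is restricted to lie within $\eta$ of $q_*(v,u)$.*

**Corollary 1.3.** *As $u\downarrow E_\infty$,*
$$u-E_*(u)\sim\frac{4(3+2\sqrt2)\,p\sqrt\gamma}{3(p-2)}\,(u-E_\infty)^{3/2}.$$

**Remark 1.4.** We prove that (1.1) is the quenched complexity at the optimal overlap $q_*$, and make no claim at other overlaps. The minima first reached from $\sigma$ are correlated with it, by part 3 of Theorem 1.1. The barrier to distant minima is a different quantity, which we do not determine.

## 2 Notation and key inputs

Constants $c,C$ never depend on $N$. Let $h(x)=-H_N(\sqrt Nx)/N$. Minima of $H_N$ become maxima of $h$ on the unit sphere, and depth becomes value. The word *index* always refers to $H_N$.

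Let $\mathfrak n$ be the north pole and $w\in\mathfrak n^\perp\cong\mathbb R^{N-1}$. As in [S17b], expand
$$h(\mathfrak n+w)=h(\mathfrak n)+\langle\nabla h(\mathfrak n),w\rangle+g(w).$$
The three terms are independent, and
$$\mathbb E\,g(w)g(w')=\xi(\langle w,w'\rangle)/N,\qquad \xi(t)=(1+t)^p-1-pt.$$
Write $\rho=|w|^2$ and $R=1+\rho$. The point $(\mathfrak n+w)/\sqrt R$ has overlap $q=R^{-1/2}$ with $\mathfrak n$, and we use $q$ and $\rho$ interchangeably. Given that $\mathfrak n$ is critical with value $u$, homogeneity shows that $h$ is given in this chart by
$$\Phi_u(w)=(u+g(w))R^{-p/2}.$$

A *latitude point* is a $w\ne0$ with $\nabla g(w)=\mu w$ for some $\mu$. Its *type* is $(\rho,F,\mu)$, where $F=g(w)$. It is *$\kappa$-stable* if $\nabla^2g(w)|_{w^\perp}\le\mu-\kappa$. With $\xi$ and its derivatives evaluated at $\rho$, we have $\Lambda=\rho\xi''/\xi'$. Set
$$\mathbf C=\begin{pmatrix}\xi&\xi'\\ \xi'&\xi''+\xi'/\rho\end{pmatrix},\qquad \Gamma(\rho,F,\mu)=\frac{1+\log\Lambda}2+\Omega\Big(\frac\mu{\sqrt{\xi''}}\Big)-\frac12(F,\mu)\mathbf C^{-1}(F,\mu)^{\mathsf T}.$$
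The nonzero critical points of $\Phi_u$ with overlap $q$ and value $v$ are exactly the latitude points of type
$$T(q,v;u)=\big(\rho,\ vR^{p/2}-u,\ pvR^{p/2-1}\big).$$
We check in Appendix A.1 that $\Theta=\Gamma\circ T$. We also use
$$\Omega(z+1/z)=\log z+\tfrac1{2z^2},\qquad\Omega'(z+1/z)=1/z\qquad(z\ge1),$$
and $\Omega(x)=x^2/4-1/2$ on $[-2,2]$.

The following standard facts are our inputs; see [AT07, AW09, BSZ20, L01].

**(I1)** Consider a Gaussian polynomial with covariance $f(\langle w,w'\rangle)/N$ on a fixed ball. With probability at least $1-e^{-N}$, its derivatives of order at most three have operator norm at most $C$. Such a bound persists, with exponentially high probability, after conditioning on bounded values of the field and its gradient at one point. Moving the standard Gaussian coefficients by $\delta\sqrt N$ in Euclidean norm changes these derivatives by at most $C\delta$.

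**(I2)** Let $\mathbf X$ be a GOE matrix of size $N-O(1)$ with entry variances $(1+\delta_{ij})/N$. Then $\mathbb P(\|\mathbf X\|>2+\epsilon)\le e^{-cN}$. Locally uniformly in $x$, we have $\mathbb E|\det(\mathbf X-x)|^j\le e^{jN\Omega(x)+o(N)}$ for $j=1,2$. For $x>2$, $N^{-1}\log|\det(\mathbf X-x)|\to\Omega(x)$ in probability, also locally uniformly.

**(I3)** For our finite-dimensional Gaussian families, the Kac–Rice formula holds with any nonnegative measurable weight whenever the gradients have a joint density. Critical points are almost surely nondegenerate.

**(I4)** For a standard Gaussian vector and a Borel set $\mathcal A$, we have $\mathbb P(\mathcal A)\,\mathbb P(\operatorname{dist}(\cdot,\mathcal A)\ge s)\le e^{-s^2/4}$.

A statement about $\Phi_{u'}$ holds *overwhelmingly near $u$* if, for some $c,\delta>0$, it has probability at least $1-e^{-cN}$ for all $|u'-u|\le\delta$ and all large $N$.

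**Lemma 2.1.** *Suppose that, overwhelmingly near $u$, the origin is a local maximum of $\Phi_{u'}$ with a given rotation-invariant property. Then that property holds for typical minima of depth $u$.*

*Proof.* We have $\nabla^2\Phi_{u'}(0)=\sqrt{p(p-1)}\,(\mathbf X-\gamma u')$ in law. By Kac–Rice, the expected number of exceptions with depth in $[u-\delta,u+\delta]$ is
$$e^{o(N)}\big(e(p-1)\big)^{N/2}\int_{u-\delta}^{u+\delta}e^{-Nu'^2/2}\,\mathbb E\big[|\det(\mathbf X-\gamma u')|\mathbf 1_{\rm exception}\big]\,du'.$$
By Cauchy–Schwarz and (I2), this is at most $e^{N(\Sigma(u)+C\delta-c/2)+o(N)}$. Apply Markov's inequality. ∎

## 3 Proof of the main results

We deduce the theorems from three propositions. The first is proved in Section 5 and the other two in Section 4.

**Proposition 3.1.** *Let $u>E_\infty$ and $v\ge E_\infty$.*

(a) *If $v\ne u$, then $q_*(v,u)$ is the unique maximizer of $\Theta(\cdot,v;u)$ on $[q_\circ(v,u),1)$.*

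(b) *There is $E_*(u)\in(E_\infty,u)$ such that $\Theta_*(v,u)$ is positive for $v<E_*(u)$, zero at $E_*(u)$, and negative for all other $v\ne u$. Also $\Theta(q,u;u)<0$ for $q\ge q_\circ(u,u)$.*

(c) *Let $v\in(E_\infty,E_*(u)]$. At $T(q_*,v;u)$ we have $\partial_F\Gamma<0$ and $\partial_\mu\Gamma<0$. At $T(q_\circ,v;u)$ we have $\partial_F\Gamma<0=\partial_\mu\Gamma$.*

(d) *$\Gamma$ is concave in $(F,\mu)$.*

**Proposition 3.2.** (a) *For fixed $\rho$ and compact $D\subset\mathbb R^2$, the expected number of latitude points with $|w|^2=\rho$ and $(F,\mu)\in D$ is at most $\exp(N\max_D\Gamma+o(N))$.*

(b) *For compact $D\subset(0,1)\times[E_\infty,\infty)$, the expected number of critical points of $\Phi_u$ with overlap and value in $D$ is at most $\exp(N\max_D\Theta+o(N))$, locally uniformly in $u$.*

**Proposition 3.3.** *Let $v\in(E_\infty,E_*(u)]$, and let $\rho_*$ correspond to $q_*(v,u)$. There is $C$ such that for each small $\eta>0$ there is $c>0$ with the following property. Overwhelmingly near $u$, there are at least $e^{N(\Theta_*(v,u)+c)}$ disjoint curves $w(\rho)$, $|\rho-\rho_*|\le\eta$, with $|w(\rho)|^2=\rho$, such that:*

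- *$|\Phi_{u'}(w(\rho))-v|\le C\eta$ throughout;*
- *$\Phi_{u'}(w(\rho_*-\eta))\ge v+c$;*
- *each curve contains a critical point of $\Phi_{u'}$ of index zero and one of index one.*

*Proof of Theorem 1.1.* By Lemma 2.1 it suffices to work overwhelmingly near $u$. Let $\bar q=q_\circ(E_*,u)$, and call $\{q\ge\bar q\}$ the cap.

*Step 1: the center.* Since $\gamma u>2$, (I2) gives $\nabla^2\Phi_{u'}(0)\le-c$. By (I1), there is $\rho_0>0$ such that $0$ is the only critical point with $\rho\le\rho_0$. Moreover $|\Phi_{u'}|\le C$ on the cap.

*Step 2: the boundary.* Let $(\bar\rho,\bar F,\bar\mu)=T(\bar q,E_*;u)$. Since $\bar q<q_*(E_*,u)$, Proposition 3.1(a) gives $\Gamma<0$ at this type. By parts (c) and (d), there is $c>0$ with $\Gamma(\bar\rho,F,\mu)\le-c$ for all $\mu$ and all $F\ge\bar F-c$.

The maximizer of $g$ on $\{|w|^2=\bar\rho\}$ is a latitude point of bounded type. Proposition 3.2(a) therefore gives $\Phi_{u'}<E_*-c_1$ on the boundary of the cap, for some $c_1>0$.

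*Step 3: the interior.* For $v\ge E_*$ we have $q_\circ(v,u)\le\bar q$. By Proposition 3.1, $\Theta\le0$ on $[\bar q,1)\times[E_*,\infty)$, with equality only at $(q_*,E_*)$.

By compactness there is $\epsilon'\in(0,c_1)$ such that $\Theta\le-c$ whenever $\rho_0\le\rho\le\bar\rho$, $E_*-\epsilon'\le v\le C$ and $\max(|q-q_*|,|v-E_*|)\ge\epsilon$. Proposition 3.2(b) excludes critical points there. By Step 2, the component of $\{\Phi_{u'}\ge E_*-\epsilon'\}$ containing $0$ lies inside the cap. This proves parts 1 and 3.

*Step 4: the connection.* Apply Proposition 3.3 with $v=E_*$. Take $\eta$ so small that $C\eta\le\epsilon$ and the curves lie inside the cap. Each curve has an endpoint in $\{\Phi_{u'}\ge E_*+c\}$.

By Step 2, the component of this set containing the endpoint lies inside the cap. So $\Phi_{u'}$ attains its maximum over that component at a critical point. By Step 3, with $c$ in place of $\epsilon$, this critical point is $0$. Thus all the curves are joined to $0$ within $\{\Phi_{u'}\ge E_*-\epsilon\}$, which proves part 2. ∎

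*Proof of Theorem 1.2.* Proposition 3.3 gives the lower bound, with overlaps arbitrarily close to $q_*$. Step 1 above, Proposition 3.1(a), Proposition 3.2(b) and Markov's inequality give the upper bound. Conclude by Lemma 2.1. ∎

## 4 Index transfer and exponential bounds

### 4.1 Curves of latitude points

We work on the event in (I1), with $\rho$ in a fixed compact subset of $(0,\infty)$.

**Lemma 4.1.** *Given $\kappa>0$, there are $\eta_0,C>0$ such that the following hold.*

(a) *Each $\kappa$-stable latitude point with $|w|^2=\rho_1$ lies on a smooth curve $w(\rho)$, $|\rho-\rho_1|\le\eta_0$, of $\kappa/2$-stable latitude points with $|w(\rho)|^2=\rho$ and $|w'|+|\mu'|\le C$. No other latitude point of the same norm lies within $1/C$ of $w(\rho)$. In particular, curves through distinct points of the same norm are disjoint.*

(b) *Suppose $\tilde g$ is within $\delta\le\eta_0$ of $g$ in $C^2$. Then each $\kappa$-stable latitude point of $\tilde g$ is within $C\delta$ of a $\kappa/2$-stable latitude point of $g$ of the same norm. Their types differ by at most $C\delta$.*

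*Proof.* The map $(w,\mu)\mapsto(\nabla g(w)-\mu w,\ (\rho-|w|^2)/2)$ has the Lipschitz derivative
$$\begin{pmatrix}\nabla^2g-\mu&-w\\-w^{\mathsf T}&0\end{pmatrix}.$$
Its inverse is bounded by a constant wherever $\nabla^2g|_{w^\perp}\le\mu-\kappa/2$. Both claims follow from the quantitative implicit function theorem. ∎

Along such a curve, set
$$V(\rho)=\Phi_u(w(\rho)),\qquad \mathsf s=\mu-p(u+F)/R .$$

**Lemma 4.2 (index transfer).** *We have $V'=\frac12R^{-p/2}\mathsf s$, and $w(\rho)$ is critical for $\Phi_u$ exactly when $V'(\rho)=0$. Almost surely, interior local maxima of $V$ then have index zero and interior local minima have index one.*

*Proof.* On the curve, $\nabla\Phi_u=R^{-p/2}\mathsf s\,w$ and $\langle w,w'\rangle=\frac12$. This gives the first two claims.

At a zero of $V'$, the minor of $\nabla^2\Phi_u$ on $w^\perp$ is $R^{-p/2}(\nabla^2g-\mu)$, which is negative definite. Differentiating $\nabla\Phi_u=2V'w$ gives $\nabla^2\Phi_u\,w'=2V''w$. So $w'$ is orthogonal to $w^\perp$ for the Hessian form, and the Schur complement of the minor equals $4\rho V''$. It is nonzero by (I3), and its sign determines the index. ∎

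### 4.2 Proof of Proposition 3.2

At a fixed $w\neq0$, the following three objects are independent:

- the tangential gradient of $g$, with i.i.d. entries of variance $\xi'/N$;
- the pair $(g,\langle w,\nabla g\rangle/\rho)$, with covariance $\mathbf C/N$;
- the minor $\nabla^2g|_{w^\perp}$, distributed as $\sqrt{\xi''}\,\mathbf X$.

The expected count in (a) is therefore
$$e^{o(N)}\Big(\frac{e\rho}{\xi'}\Big)^{N/2}\int_De^{-\frac N2(F,\mu)\mathbf C^{-1}(F,\mu)^{\mathsf T}}\,\mathbb E\big|\det(\sqrt{\xi''}\,\mathbf X-\mu)\big|\,dF\,d\mu,\tag{4.1}$$
and (I2) applies.

For (b), use Kac–Rice in $\mathbb R^{N-1}$ and integrate over $(\rho,v)$, with $(\rho,F,\mu)=T(q,v;u)$. The powers of $R$ in the density and in the determinant cancel, up to a bounded factor.

The matrix $\mathbf M=\sqrt{\xi''}\,\mathbf X-\mu$ is now bordered by a vector $Z$ and a scalar $Z_0$. These are independent of $\mathbf X$ and have bounded conditional second moments. The determinant is $Z_0\det\mathbf M-Z^{\mathsf T}\operatorname{adj}(\mathbf M)Z$. By rotational invariance, the second term has the law of $|Z|^2$ times a principal minor of $\mathbf M$ of size one less. So (I2) gives the same exponential bound, and $\Gamma\circ T=\Theta$ finishes the proof. ∎

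### 4.3 Proof of Proposition 3.3

We need the following lower bound, proved in Section 6.

**Proposition 4.3.** *Let $E_\infty<v<u$ with $\Theta_*(v,u)>0$. Put $(\rho,F,\mu)=T(q_*,v;u)$ and $\kappa=\frac14\sqrt{\xi''(\rho)}\,(\gamma v-2)$. For each $\epsilon>0$, with probability at least $1-e^{-cN}$, there are at least $e^{N(\Theta_*(v,u)-\epsilon)}$ $\kappa$-stable latitude points with $|w|^2=\rho$ and type within $\epsilon$ of $(\rho,F,\mu)$.*

Now take $v,u$ as in Proposition 3.3 and write $\Theta_*=\Theta_*(v,u)\ge0$. Use $(\rho,V,\mathsf s)$ as coordinates on types:
$$F=VR^{p/2}-u,\qquad\mu=\mathsf s+pVR^{p/2-1}.$$
Near $(\rho_*,v,0)$ the function $\Gamma$ is smooth, and $\partial_{\mathsf s}\Gamma=\partial_\mu\Gamma<0$. So on a compact neighborhood $\mathcal U$ of this point, $\{\Gamma=\Theta_*\}$ is a smooth graph $\mathsf s=\mathsf S(\rho,V)$, and
$$\Gamma\ge\Theta_*-\epsilon\quad\Longrightarrow\quad\mathsf s\le\mathsf S(\rho,V)+C\epsilon.\tag{4.2}$$
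By Proposition 3.1(a), $\psi(\rho):=\frac12R^{-p/2}\mathsf S(\rho,v)$ is negative for $\rho\ne\rho_*$ and vanishes at $\rho_*$.

Fix a small $\eta$ and let $I=[\rho_*-\eta,\rho_*+\eta]$. We will choose $\epsilon\ll\eta$. The constants $C$ below depend on neither.

*Step 1: starting points.* Since $\partial_u\Theta_*=-\partial_F\Gamma>0$, we can write $\Theta_*(v,u+\epsilon)=\Theta_*+3c_1$ with $c_1>0$. Apply Proposition 4.3 to $(v,u+\epsilon)$ with a tolerance much smaller than $\epsilon$ and $c_1$. We obtain at least $e^{N(\Theta_*+2c_1)}$ stable latitude points with a common $\rho=\rho_1$, where $|\rho_1-\rho_*|\le C\epsilon$.

The target type has $\mathsf s=p\epsilon/(1+\rho_1)$ in our coordinates. So these points satisfy
$$|V-v|\le C\epsilon,\qquad \epsilon/C\le\mathsf s\le C\epsilon.$$
Their stability constant is bounded below as $\epsilon\to0$. For small $\eta$, Lemma 4.1 continues them to disjoint curves over $I$, with types in $\mathcal U$ and $|V-v|\le C\eta$.

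*Step 2: discarding curves.* Take an $\epsilon$-net of $I$. By Proposition 3.2(a), with exponentially high probability each net value of $\rho$ carries at most $e^{N(\Theta_*+c_1)}$ latitude points with type in $\mathcal U$ and $\Gamma\le\Theta_*$. Discard the curves through them. At least $e^{N(\Theta_*+c_1)}$ curves remain. Since types vary in a Lipschitz way, $\Gamma\ge\Theta_*-C\epsilon$ along each remaining curve.

*Step 3: the differential inequality.* By (4.2) and Lemma 4.2, $W=V-v$ satisfies
$$W'\le\psi(\rho)+C\epsilon+\lambda(\rho)W,\qquad|\lambda|\le C,\qquad |W(\rho_*)|\le C\epsilon .$$
For small $\eta$, the factor $\chi=\exp(-\int_{\rho_*}^\rho\lambda)$ lies in $[\frac12,2]$. Hence $(\chi W)'\le\psi/2+C\epsilon$. Integrate from $\rho_*$ in both directions and take $\epsilon$ small. This gives $c_2=c_2(\eta)>0$ with
$$W(\rho_*-\eta)>c_2,\qquad |W(\rho_1)|<c_2,\qquad W'(\rho_1)>0,\qquad W(\rho_*+\eta)<-c_2 .$$
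These inequalities hold with a margin independent of $N$. They therefore persist when $u$ is replaced by any $u'$ close enough to it.

It follows that $V$ has an interior minimum on $[\rho_*-\eta,\rho_1]$ and an interior maximum on $[\rho_1,\rho_*+\eta]$. Lemma 4.2 completes the proof. ∎

## 5 Analysis of the variational problem

We now prove Proposition 3.1. Throughout, $S(x)=\sinh x-x$.

*Part (d).* The function $\Omega'$ is continuous and $\Omega''\le\frac12$ almost everywhere. The quadratic form in $\Gamma$ equals $\mu^2/(\xi''+\xi'/\rho)$ plus the square of a linear form. Since $\xi'/\rho\le\xi''$, concavity follows.

*Part (a).* At the type $T(q,v;u)$, let $(a,b)^{\mathsf T}=\mathbf C^{-1}(F,\mu)^{\mathsf T}$ and $B=b\sqrt{\xi''}$. Then
$$\partial_F\Gamma=-a,\qquad\partial_\mu\Gamma=\frac{1/z-B}{\sqrt{\xi''}},\qquad B=\frac{\gamma\theta(u-\theta v)}{1-\theta^2},\tag{5.1}$$
where the last identity is proved in Appendix A.1.

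Vary $\rho$ at fixed $v$ and $u$. Then $F'=\mu/2$ and $\mu'=\mu\xi'''/(2\xi'')$, while $\mu/\sqrt{\xi''}=z+1/z$ stays constant. Thus
$$2\partial_\rho\Theta=(\log\Lambda)'+(a,b)\mathbf C'(a,b)^{\mathsf T}-a\mu-b\mu\,\xi'''/\xi'' .$$
Use $\mu=a\xi'+b(\xi''+\xi'/\rho)$ to eliminate $a$. The last three terms then sum to $(\log\Lambda)'(b^2\xi''-b\mu)$, so
$$2\partial_\rho\Theta=(\log\Lambda)'\,(B-z)(B-1/z).$$
Here $(\log\Lambda)'>0$. Indeed, $\Lambda$ is the mean of $j-1$ under the weights $j\binom pj\rho^j$, $2\le j\le p$.

By (5.1),
$$B-z=-\frac{(\theta-zz_0)(\theta-z/z_0)}{z(1-\theta^2)},$$
and the same identity holds with $1/z$ in place of $z$. For $q>q_\circ$, the derivative $\partial_\rho\Theta$ therefore has the sign of $\theta-\theta(q_*)$. This proves (a). It also shows that

- $B=z$ at $q_*$ if $v<u$;
- $B=1/z$ at $q_*$ if $v>u$;
- $B=1/z$ at $q_\circ$.

*The value at these points.* Suppose $B\in\{z,1/z\}$, and put
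$$Y=\Lambda/B^2,\qquad y=Y-1,\qquad\phi=\xi/(\rho\xi').$$
Then $b\mu=1+B^2$, which gives $ab\xi'=y/Y$ and $a=yb/\rho$. Consequently $aF=\phi y^2/Y+y/Y$. Define
$$2\mathcal G=\log Y-\frac yY-\phi\frac{y^2}Y=(1-2\phi)(\cosh\log Y-1)-S(\log Y).$$
Substituting into $\Gamma$ gives
$$\Theta=\mathcal G\quad\text{if }B=1/z,\qquad\qquad\Theta=\mathcal G-S(2\log z)\quad\text{if }B=z.\tag{5.2}$$

The next lemma is the main place where the particular form of $\xi$ enters.

**Lemma 5.1.** *Suppose $B=z$ and $Y>1$. Let $f(t)=(b/\rho)^2\xi(\rho t)$ and $k(t)=1+y(1-t)$. Then $f(1)=\phi/Y$, $f'(1)=1/Y$, $f''(1)=z^2$, and*
$$D(t):=\frac t{Yk(t)}-f'(t)>0\qquad(0<t<1).$$

*Proof.* The values at $1$ follow from the definitions. The derivative $D'=k^{-2}-f''$ has the sign of $(f'')^{-1/2}-k$. This function is strictly convex, because $f''$ is proportional to $(1+\rho t)^{p-2}$. It is also nonpositive at $1$. Since $D(0)=D(1)=0$, it follows that $D$ first increases and then decreases. ∎

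*Parts (b) and (c).* Let $v<u$ and $q=q_*$, and write $\ell=\log\Lambda>0$.

We first show that $Y\le1$ implies $\Theta_*<0$. Put $d=-\log Y\ge0$, so that $2\log z=\ell+d$. The inequality $\det\mathbf C>0$ says $\phi>1/(1+\Lambda)$. Hence $1-2\phi<\tanh(\ell/2)\le\sinh\ell$. The addition formula gives $S(\ell+d)\ge S(d)+\sinh\ell\,(\cosh d-1)$. Therefore
$$2\Theta_*=(1-2\phi)(\cosh d-1)+S(d)-2S(\ell+d)\le-S(\ell+d)<0 .$$

So $\Theta_*\ge0$ implies $Y>1$, and hence $a>0$. If in addition $v>E_\infty$, then (5.1) gives $\partial_F\Gamma<0$ and $\partial_\mu\Gamma<0$. Since $\partial_q\Theta=0$ at $q_*$, we obtain $\partial_v\Theta_*<0$ there.

At $v=E_\infty$ we have $z=1$ and $Y=\Lambda>1$. Lemma 5.1 then gives $2\Theta_*=2\mathcal G=y^2\int_0^1D>0$. As $v\uparrow u$, we have $Y\to z_0^{-2}<1$, so $\Theta_*$ is eventually negative. Every zero is a downcrossing, so there is exactly one in $(E_\infty,u)$.

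When $B=1/z$, we have $Y=\Lambda z^2>1$, so $\partial_F\Gamma<0=\partial_\mu\Gamma$. This completes (c). It also shows that $\Theta_*$ decreases for $v>u$.

As $v\downarrow u$, we have $\Lambda\to1$ and $\phi\to\frac12$. So $\Theta_*\to-\frac12S(2\log z_0)<0$ by (5.2). This proves (b) for $v>u$. The claim at $v=u$ follows from (a) by letting $v\downarrow u$. ∎

## 6 High moments and the proof of Proposition 4.3

Keep the notation of Lemma 5.1, at the type $T(q_*,v;u)$. Here $z>1$, and $Y>1$ because $\Theta_*>0$. Put $\zeta=z^2$ and $G(\tau)=(b/\rho)\,g(\sqrt\rho\,\tau)$. This field has covariance $f(\langle\tau,\tau'\rangle)/N$. Latitude points of the target type become critical points of $G$ on the unit sphere with
$$G(\tau)=e:=yf(1)+f'(1),\qquad\nabla G(\tau)=r\tau,\qquad r:=1+\zeta .$$
Define
$$A(t)=\frac{f'(1)-f'(t)}{1-t},\qquad U(t)=yf(t)+tf'(t)+\sqrt{t(1-t)f'(t)\,(1-Yf'(t))}.$$

### 6.1 Good points

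Fix $\epsilon>0$ and a small $\delta\in(0,\epsilon)$. A critical point $\tau$ of $G$ on the unit sphere is *good* if:

- **(G1)** its value and multiplier are within $\delta$ of $e$ and $r$;
- **(G2)** it corresponds to a $2\kappa$-stable latitude point, and $N^{-1}\log|\det|$ of its Hessian is within $\epsilon$ of $\log z+\Omega(z+1/z)$;
- **(G3)** every other critical point $\tau'$ satisfies $\langle\tau,\tau'\rangle\le1-c_0$;
- **(G4)** $G(m)\le U(t)+\epsilon$ whenever $t\in[0,1]$ and both $|m|^2$ and $\langle m,\tau\rangle$ are within $\delta$ of $t$.

The constant $c_0>0$ is the one supplied by (I1) and Lemma 4.1(a). It does not depend on $\epsilon$ or $\delta$. Let $\mathcal N$ be the number of good points.

**Lemma 6.1.** *For small $\delta$ and large $N$, $\mathbb E\mathcal N\ge e^{N(\Theta_*-C\epsilon)}$.*

*Proof.* Condition on $G(\tau)=e'$ and $\nabla G(\tau)=r'\tau$, with $(e',r')$ as in (G1). By (4.1) with a weight, it suffices to show that (G2)–(G4) have conditional probability tending to one.

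The Hessian is $z\mathbf X-r'$, so (G2) follows from (I2). Then (G3) follows from (I1) and Lemma 4.1(a).

For (G4), fix $t$ and consider $m=t\tau+\sqrt{t(1-t)}\,\omega$, with $\omega\perp\tau$ a unit vector. The vector $(e,r)$ equals $(y,1)$ multiplied by $N$ times the covariance matrix of $(G(\tau),\langle\tau,\nabla G(\tau)\rangle)$. Hence the conditional mean of $G(m)$ is $yf(t)+tf'(t)+O(\delta)$.

Up to an additive constant, $N$ times the conditional covariance is
$$\Pi(s)=f\big(t^2+t(1-t)s\big)-Yf'(t)^2\,t(1-t)\,s,\qquad s=\langle\omega,\omega'\rangle .$$
This polynomial has nonnegative coefficients, since $f'(t)^2\le f'(1)f'(t^2)$. So $\Pi(1)-\Pi(s)\le\Pi'(1)(1-s)$ on $[-1,1]$.

By Sudakov–Fernique comparison with a linear process, the expected maximum of the centered field is at most $\sqrt{\Pi'(1)}$. This is the last term of $U(t)$. The Borell–TIS inequality on a finite net of $t$, together with the Lipschitz bound in (I1), gives (G4). ∎

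### 6.2 The bounding function

Set $\mathcal L=\frac12+\log z+\Omega(z+1/z)=\frac12+\log\zeta+\frac1{2\zeta}$. For $0\le t<1$, write $A=A(t)$ and define
$$\mathsf v_t=\alpha^2\big[f(1)-f(t)-(1-t)f'(t)\big]+2\alpha\beta(1-t)A+\beta^2(A+\zeta),$$
$$\Psi_t(\alpha,\beta)=\mathcal L-\tfrac12\log A+\tfrac12\mathsf v_t-\alpha\,(e-U(t))-\beta r .$$
This will bound the complexity per point of a large equidistant tuple whose barycenter has squared norm $t$.

**Lemma 6.2.** *For each $t\in[0,1)$ there are $\alpha\in\{0,y\}$ and $\beta$, bounded uniformly in $t$, such that $\Psi_t(\alpha,\beta)\le\Theta_*$.*

*Proof.* Write $k=k(t)$, $K=k-1=y(1-t)$ and $x=kA$. Lemma 5.1 gives $Yf'(t)\le t/k$, which is equivalent to $x\ge1$. Also $A\le\zeta$, since $f''$ is increasing.

*Case 1: $k\le\zeta$.* Then $1/\zeta\le A\le\zeta$. Take $\alpha=0$ and $\beta=r/(A+\zeta)$, so that
$$\Psi_t=\mathcal L-\frac12\log A-\frac{(1+\zeta)^2}{2(A+\zeta)}.$$
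This is convex in $\log A$ for $A\le\zeta$. With $s=\log\zeta$, its values at $A=\zeta$ and $A=1/\zeta$ are
$$-\tfrac12S(s)\qquad\text{and}\qquad\tfrac32s-\sinh s-\tfrac12\tanh s .$$
The first is negative. The second is nonpositive, because $2\cosh s+\cosh^{-2}s\ge3$. Thus $\Psi_t\le0<\Theta_*$.

*Case 2: $k\ge\zeta$.* Take $\alpha=y$ and $\beta=1-(x-1)/(A+\zeta)$. Put
$$P_1=tA,\qquad P_2=Yf'(t)=1-Y(1-t)A .$$
Then $P_1-P_2=x-1$ and $yU(t)=y^2f(t)+ytf'(t)+K\sqrt{P_1P_2}$. Subtracting (5.2) gives
$$\Psi_t-\Theta_*=\frac12\Big[A-1-\log(AY)+y^2f(t)-\frac yY\Big]+KA+\frac{y(2t-K)}{2Y}P_2+K\sqrt{P_1P_2}-\frac{(x-1)^2}{2(A+\zeta)}.$$
Integrating Lemma 5.1 yields $y^2f(t)\le\log(Y/k)-yt/Y$. We also use
$$2\sqrt{P_1P_2}=P_1+P_2-(\sqrt{P_1}-\sqrt{P_2})^2,\qquad y(2t-K)+KY=y(1+t).$$
Together these give
$$\Psi_t-\Theta_*\le\frac{x-1-\log x}2-\frac{(x-1)^2}{2(A+\zeta)}-\frac K2\big(\sqrt{P_1}-\sqrt{P_2}\big)^2 .$$
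Now $\log x\ge2(x-1)/(x+1)$. Also $(\sqrt{P_1}+\sqrt{P_2})^2\le2(P_1+P_2)\le2(x+1)/k$. Therefore
$$\Psi_t-\Theta_*\le\frac{(x-1)^2}{2(x+1)}\Big[1-\frac{x+1}{A+\zeta}-\frac{Kk}2\Big].$$
Since $x\ge A$, $k(A+\zeta)\ge2$ and $K\ge\zeta-1$, we have
$$1-\frac{x+1}{A+\zeta}\le\frac{\zeta-1}{A+\zeta}\le\frac{Kk}2 .$$
So the bracket is nonpositive. ∎

### 6.3 The high moment

**Lemma 6.3.** *Given $\epsilon$, for $n$ large, then $\delta$ small, then $N$ large, we have $\mathbb E\mathcal N^n\le e^{nN(\Theta_*+C\epsilon)}$. The constant $C$ is independent of $\epsilon$ and $n$.*

*Proof.* *Step 1: equidistant tuples.* Partition $[-1,1]$ into intervals of length at most $\delta$. Color each pair of good points by the interval containing their inner product. By Ramsey's theorem there is $n_0$ such that any $n_0$ good points contain $2n$ whose pairs all have the same color.

Let $\nu$ be the left endpoint of that interval. By (G3), and because the sum of the $2n$ points has nonnegative squared norm, for small $\delta$ we have
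$$-\frac1{2n-2}\le\nu\le1-c_0 .$$
Call an $n$-tuple of distinct good points *regular* if all its pairs have one such color. Every set of $n_0$ good points contains a regular tuple. Double counting then gives
$$\mathcal N^n\le C(n,\delta)\,(1+\mathcal N_{\rm reg}).$$
Since $\Theta_*>0$, it suffices to bound the expected number of regular tuples of one color.

*Step 2: Kac–Rice.* Let $\tau_1,\dots,\tau_n$ have Gram matrix $\mathbf Q$ and span $\mathsf W$. For small $\delta$, the matrix $\mathbf Q$ ranges over a compact set of positive definite matrices.

The components of the gradients orthogonal to $\mathsf W$ are independent of $G|_{\mathsf W}$. In each direction they have covariance $f'(\mathbf Q)/N$, with $f'$ applied entrywise.

The other $n(n-1)$ tangential components form a vector $\mathsf X$ determined by $G|_{\mathsf W}$. It is nondegenerate, because $G$ has a cubic term and a cubic form can have arbitrary gradients at linearly independent points. So its density at $0$ is polynomial in $N$.

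The Gram matrix of $n$ uniform points has density $N^{O(1)}(\det\mathbf Q)^{(N-n-2)/2}$. We bound the Hessian determinants using (G2).

Suppose $\mathsf L$ is a linear functional of $G|_{\mathsf W}$ with variance $\mathsf v/N$, and that $\mathsf L\ge\mathsf a$ whenever all the $\tau_i$ are good. Conditioning on $\mathsf X=0$ keeps $\mathsf L$ centered and does not increase its variance. Hence
$$\mathbb P(\mathsf L\ge\mathsf a\mid\mathsf X=0)\le e^{N(\mathsf v/2-\mathsf a)}.$$
The exponential growth rate of the expected number of regular tuples is therefore at most
$$\sup_{\mathbf Q}\Big\{n(\mathcal L+\epsilon)+\frac12\log\frac{\det\mathbf Q}{\det f'(\mathbf Q)}+\frac{\mathsf v}2-\mathsf a\Big\}.\tag{6.1}$$

*Step 3: the functional.* Let $m=\frac1n\sum_i\tau_i$ and $t=(1+(n-1)\nu)/n$. Then $t\in(0,1-c_0/2]$, and both $|m|^2$ and $\langle m,\tau_i\rangle$ are within $\delta$ of $t$. With $(\alpha,\beta)$ from Lemma 6.2, set
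$$\mathsf L=\sum_{i=1}^n\Big[\alpha\big(G(\tau_i)-G(m)\big)+\frac\beta{1-t}\langle\tau_i-m,\nabla G(\tau_i)\rangle\Big].$$
Since $\alpha\ge0$, conditions (G1) and (G4) allow us to take
$$\mathsf a=n\big[\alpha(e-U(t))+\beta r-C\epsilon\big].$$

For fixed $n$, the other terms in (6.1) are uniformly continuous in $\mathbf Q$. At a cost tending to zero with $\delta$, we may thus set all off-diagonal entries equal to $\nu$. Then
$$\frac{\det\mathbf Q}{\det f'(\mathbf Q)}=A(\nu)^{1-n}\,\frac{1+(n-1)\nu}{f'(1)+(n-1)f'(\nu)}\le\frac{A(\nu)^{1-n}}{f''(0)},$$
because $f'(\mathbf Q)\succeq f''(0)\mathbf Q$. Also $A(\nu)=A(t)+O(1/n)$.

It remains to compute $\mathsf v$. The vectors $\sigma_i=\tau_i-m$ are orthogonal to $m$ and sum to zero. They satisfy $|\sigma_i|^2=1-t$ and $\langle\sigma_i,\sigma_j\rangle=-(1-t)/(n-1)$ for $i\ne j$.

Because they sum to zero, $\mathsf L$ is unchanged if $G(m+\sigma)$ is replaced by $G(m+\sigma)-G(m)-\langle\nabla G(m),\sigma\rangle$. On $m^\perp$, this field has covariance $\tilde f(\langle\sigma,\sigma'\rangle)/N$, where
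$$\tilde f(s)=f(t+s)-f(t)-sf'(t).$$
After this replacement, each summand of $\mathsf L$ has variance $\mathsf v_t/N$. Since $\tilde f(0)=\tilde f'(0)=0$, distinct summands have covariance $O(n^{-2})/N$. Thus $\mathsf v=n\mathsf v_t+O(1)$.

So (6.1) is at most $n[\Psi_t(\alpha,\beta)+C\epsilon]+O(1)+o_\delta(1)$, where the $O(1)$ term is uniform in $n$ and $\nu$. Lemma 6.2 finishes the proof. ∎

### 6.4 Conclusion

Hölder's inequality and Lemmas 6.1 and 6.3 give
$$\mathbb P\big(\mathcal N\ge\tfrac12\mathbb E\mathcal N\big)\ge\Big(\frac{\mathbb E\mathcal N}{2\|\mathcal N\|_n}\Big)^{n/(n-1)}\ge e^{-C\epsilon N}.$$
By (I4), with probability at least $1-e^{-cN}$, the coefficients of $g$ lie within $C\sqrt{\epsilon N}$ of a realization $\tilde g$ in this event. By (I1), $g$ and $\tilde g$ are then $C\sqrt\epsilon$-close in $C^2$.

Lemma 4.1(b) moves each good point of $\tilde g$ by at most $C\sqrt\epsilon$, to a $\kappa$-stable latitude point of $g$. For small $\epsilon$ these points remain distinct, by (G3). There are at least $e^{N(\Theta_*-C\epsilon)}$ of them, and their types are within $C\sqrt\epsilon$ of the target. Since $\epsilon$ is arbitrary, Proposition 4.3 follows. ∎

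## Appendix

### A.1 Covariance identities

With $q=e^{-s}$ we have $\theta=(p-1)\sinh s/\sinh((p-1)s)$. This gives the monotonicity of $\theta$.

Let $X=R^{p-1}-1$. Then $\xi'=pX$, $\xi''=p(p-1)R^{p-2}$ and $\theta X=(p-1)\rho R^{p/2-1}$. Expanding at the type $T(q,v;u)$ gives
$$\det\mathbf C=\frac{pX^2(1-\theta^2)}\rho,\qquad\xi\mu-\xi'F=pX(u-\theta v).$$
Hence
$$b=\frac{\rho\,(u-\theta v)}{X(1-\theta^2)},\qquad(F,\mu)\mathbf C^{-1}(F,\mu)^{\mathsf T}=\frac1\xi\Big[F^2+p\rho\,\frac{(u-\theta v)^2}{1-\theta^2}\Big].$$
The first formula gives $B$ in (5.1). In the second, multiplying numerator and denominator by $q^{2p}$ gives $\Gamma\circ T=\Theta$.

### A.2 Proof of Corollary 1.3

Write $\ell=\log\Lambda(q_*)$ and $\omega=2\log z$, so that $\log Y=\ell-\omega$. As $\ell\to0$,
$$1-2\phi\sim\frac\ell3,\qquad\log\frac{z_0}z=-\log\theta\sim\frac{p\,\ell^2}{6(p-2)} .$$
For fixed $u$, the ratio $\omega/\ell$ increases from $0$ to $\infty$ as $v$ goes from $E_\infty$ to $u$. At any fixed ratio in $(0,1)$, letting $u\downarrow E_\infty$ in (5.2) gives
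$$12\,\Theta_*=\omega\big[(\ell-\omega)^2-2\omega^2\big]+o(\ell^3).$$
By Proposition 3.1(b), the zero $v=E_*(u)$ therefore satisfies $\ell/\omega\to1+\sqrt2$. Finally,
$$\gamma(u-E_\infty)\sim\frac{\omega^2}4,\qquad\gamma(u-E_*)\sim\omega\log\frac{z_0}z\sim\frac{(3+2\sqrt2)\,p}{6(p-2)}\,\omega^3 .$$
Eliminating $\omega$ proves the corollary. ∎
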